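# Convergence in law for the maximal nesting depth of critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider critical site percolation on the triangular lattice in a domain of size $N$, and let $H$ be the largest number of cluster boundaries surrounding a common point. We prove that $H$ grows like $0.79577\ldots\times\log N$ and has fluctuations of order one. After centring, its law is asymptotically a discrete Gumbel distribution, shifted by the logarithm of a derivative martingale of $\mathrm{CLE}_6$. The leading constant is the one predicted by Miller, Watson and Wilson. The proof needs no rate of convergence to the scaling limit.

## 1. Introduction

We consider critical site percolation on the triangular lattice with unit mesh. Sites are identified with hexagons, which are coloured blue or yellow by independent fair coins. A *lattice domain* is a finite set $V$ of sites with connected complement. Once $V^c$ is coloured blue, the edges separating the two colours form disjoint simple loops.

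The *depth* of a site is the number of loops surrounding it. Equivalently, it is the least number of colour changes on a path from the site to $V^c$. The depth of a loop is that of the sites just inside it. We study the maximal depth $H(V)$, which is the height of the tree of clusters rooted at the boundary cluster.

The depth of a given site is well understood. It has the law of a critical first-passage time, for which Kesten and Zhang [11] proved a central limit theorem and Yao [17] found the growth rate $(2\sqrt3\pi)^{-1}\log N$.

Extreme nesting has mostly been studied in the continuum. Miller, Watson and Wilson [14] computed the dimension of the set of points around which CLE loops accumulate at a given rate. They found that the largest rate for $\mathrm{CLE}_6$ is $0.79577\ldots$, and noted that for lattice models their theorem gives only predictions. Yao [18] transferred some lower bounds to the lattice and left the matching upper bounds open. An unpublished manuscript of Aïdékon [2] introduced additive and derivative martingales for nested conformal loops (see the account in [5]) and studies the extremal process of their conformal radii. We have not been able to consult it and do not use it. To our knowledge, even the law of large numbers for $H$ was open.

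Our aim is to find the limit law of $H$. The result is the analogue for percolation of the theorems for branching random walks [1, 13] and for the discrete Gaussian free field [7].

For a Jordan domain $D$, let $D_N$ be the set of hexagons contained in $ND$. Take a nested $\mathrm{CLE}_6$ in $D$. Let $\mathcal U_n(z)$ be the component of $z$ in the complement of the $n$-th loop surrounding $z$, and let $r_n(z)$ be its conformal radius at $z$. Besides the RSW and BK inequalities, we use two known facts.

* **(CN)** [9] The loops of $D_N$, scaled by $1/N$, converge in law to $\mathrm{CLE}_6$ in $D$. In a suitable coupling, for fixed $z$ and $n$, the loop of depth $n$ around $Nz$ converges a.s., as a curve, to the $n$-th loop around $z$. The limit is conformally invariant, and given its first $n$ generations, the domains $\mathcal U_n$ contain independent copies of it.
* **(SSW)** [15] The variables $T_n=\log(r_{n-1}(z)/r_n(z))$ are i.i.d., have a bounded density, and satisfy
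$$\mathbf E[e^{-sT_1}]=e^{-\psi(s)},\qquad \psi(s)=\log\Big(2\cosh\big(\pi\sqrt{4s/3-1/9}\big)\Big),\qquad s\ge0.$$

The function $\psi$ is strictly concave, and $\psi(s)/(s+2)$ has a unique maximiser $s_*\approx2.17$. Set
$$\alpha=s_*+2,\qquad \theta=\psi(s_*)\approx5.24,\qquad \nu=\frac{\alpha}{\theta}=\frac1{\psi'(s_*)}=0.79577\ldots$$
With $X_n(z)=-\alpha\log r_n(z)-\theta n$, the limit of the *derivative martingale* is
$$Z(D)=\lim_{n\to\infty}\int_D X_n(z)\,e^{\theta n}r_n(z)^{s_*}\,dz .$$

**Theorem 1.1.** *There are real numbers $m_N\sim\nu\log N$ such that, for every Jordan domain $D$, we have $0<Z(D)<\infty$ a.s. and*
$$\lim_{N\to\infty}\ \sup_{k\in\mathbb Z}\Big|\mathbf P\big(H(D_N)<k\big)-\mathbf E\exp\big(-Z(D)\,e^{-\theta(k-m_N)}\big)\Big|=0 .$$

**Remark.** Since $H$ is an integer, $H(D_N)-m_N$ converges in law along sequences on which $m_N$ converges modulo $1$. We expect that $m_N=\nu\log N-\frac{3}{2\theta}\log\log N+\text{const}+o(1)$. We do not prove this expansion.

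**Corollary 1.2.** *The variables $H(D_N)-m_N$ have uniformly exponential tails. In particular $\mathbf EH(D_N)\sim\nu\log N$ and $\operatorname{Var}H(D_N)=O(1)$. Moreover $m_{aN}-m_N\to\nu\log a$ for every $a>0$.*

As in [1, 13], we obtain the limit law by conditioning on a large fixed generation and multiplying the tail probabilities of its members. The method used there to estimate the tail is not available here. The deepest nests run through all scales down to the mesh, whereas (CN) describes only finitely many scales at a time.

We use instead the fact that the branching recursion commutes exactly with shifts of the depth. This allows us to bound the decay rate of the tail from both sides. One of the two bounds propagates the steepness of the tail through the recursion, an idea due to Bramson and Zeitouni [8]. Together, the bounds reduce the tail to an annulus probability, which conformal invariance evaluates.

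Section 2 states the main estimates and deduces Theorem 1.1. Section 3 passes from the tail to the law. Section 4 proves tightness and the two bounds on the decay rate, and Section 5 computes the tail. The appendices treat annulus probabilities and the derivative martingale.

## 2. Main steps of the proof of Theorem 1.1

Let $\mathbb D(x,r)$ be the open disc and $\mathbb D$ the unit disc. Let $B_r(x)$ be the set of hexagons contained in $\mathbb D(x,r)$, and $B_r=B_r(0)$. For a site $x$, let $d_V(x)$ be its distance to the hexagons outside $V$. For $x\in V$, let $r_V(x)$ be the conformal radius at $x$ of its component of $V$, so that $d_V\le r_V\le4d_V$. We write $\int_V$ for $\frac{\sqrt3}2\sum_{x\in V}$. Put
$$u_V(k)=\mathbf P(H(V)\ge k),\qquad \lambda_V(k)=-\log(1-u_V(k)),$$
$$g(r,k)=u_{B_r}(k),\qquad k_r=\max\{k:g(r,k)\ge\tfrac12\}.$$

For a loop $\gamma$, let $|\gamma|\ge1$ be its diameter. Let $U_\gamma$ be the lattice domain formed by the sites enclosed by $\gamma$ and not adjacent to it. Let $\mathcal L_m=\mathcal L_m(V)$ be the set of loops of depth $m$, let $\mathcal G_m=\{U_\gamma:\gamma\in\mathcal L_m\}$, and let $\mathcal F_m=\sigma(\mathcal L_1,\dots,\mathcal L_m)$. A loop is *small* if $\operatorname{dist}(\gamma,V^c)\ge100|\gamma|$, and *large* otherwise.

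Exploring the boundary cluster reveals no site of the sets in $\mathcal G_1$, and all their outer neighbours are yellow. By iteration and colour symmetry,
$$\mathbf P(H(V)<k\mid\mathcal F_m)=e^{-\Lambda_m(k)},\qquad \Lambda_m(k)=\sum_{U\in\mathcal G_m}\lambda_U(k-m),\qquad k>m.\tag{2.1}$$
The description by colour changes shows that $H$ is increasing in $V$. By independence,
$$\sum_i\lambda_{V_i}(k)\le\lambda_V(k)\quad\text{for disjoint }V_i\subset V.\tag{2.2}$$

### 2.1 Main preliminary results

**Proposition 2.1.** *Let $\vartheta<\theta$ and $\beta<\alpha$. There are $\eta,C>0$ such that the following hold.*

*(i) If $u_V(k)\le\eta$, then $u_V(k+j)\le Ce^{-\vartheta j}u_V(k)$ for all $j\ge0$.*

*(ii) If $g(R,k)\le\eta$ and $r\le R$, then $g(r,k)\le C(r/R)^\beta g(R,k)$.*

*(iii) For every $\varepsilon>0$ there is $L$ such that $g(R,k)\ge\varepsilon$ implies $g(\varepsilon R,k-L)\ge1-\varepsilon$. The variables $H(B_R)-k_R$ have uniformly exponential tails.*

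*(iv) We have $k_N\sim\nu\log N$. For fixed $i\in\mathbb Z$, all large $N$ and all $r$, we have $g(r,k_N+i)\le C_i(r/N)^\beta$.*

In the next two statements, $K\ge1$ and $i\in\mathbb Z$ are fixed, $k=k_N+i$, and $N\to\infty$. The symbol $o_V$ denotes a term that is $o(|V|/N^2)$, uniformly over lattice domains $V\subset B_{KN}$. The constants $C$ and $\eta$ do not depend on $K$ or $i$.

**Proposition 2.2.** *For every $\vartheta>\theta$ there is $C$ such that, for each fixed $j\ge0$,*
$$u_V(k)\le Ce^{\vartheta j}u_V(k+j)+o_V .$$

**Proposition 2.3.** *Let $c_0=(s_*+1)/\pi$. For every $\varepsilon>0$ there is $\eta>0$ such that the following hold.*

*(i) Uniformly in $a\in[\frac12,2]$, $j\in\{0,1\}$ and $R\in[N/K,KN]$ with $g(R,k)\le\eta$,*
$$g(aR,k+j)=(1\pm\varepsilon)\,a^\alpha e^{-\theta j}g(R,k)+o(1).$$
*(ii) If $u_V(k)\le\eta$, then*
$$u_V(k)=(1\pm\varepsilon)\,c_0\int_V r_V(x)^{-2}g(r_V(x),k)\,dx+o_V .$$

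**Lemma 2.4.** *For every $\vartheta>0$ there is $C$ such that, for all $V$, $k$ and $m$,*
$$\mathbf E\sum_{\gamma\in\mathcal L_m\text{ large}}\lambda_{U_\gamma}(k)\le Ce^{-\vartheta m}\lambda_V(k).$$

**Proposition 2.5.** *The limit $Z(D)$ exists a.s., is finite and nonnegative, and $Z(aD)$ has the law of $a^\alpha Z(D)$. Let $f\ge0$ be nondecreasing, and set $Y_\ell(D)=\int_Df(X_\ell)e^{\theta\ell}r_\ell^{s_*}dz$. If $(Y_\ell(\mathbb D))_\ell$ is tight, then there are $c\ge0$ and a subsequence along which $Y_\ell(D)\to cZ(D)$ in probability for every $D$.*

By Helly's theorem, every sequence $N\to\infty$ has a subsequence along which
$$G(r,i)=\lim_N g(rN,k_N+i)$$
exists for all $r>0$ and $i\in\mathbb Z$. Fix such a subsequence. For the $\mathrm{CLE}_6$ in $D$, put
$$\rho_\ell=\sup_zr_\ell(z),\qquad J_\ell(D,i)=c_0\int_Dr_\ell(z)^{-2}G(r_\ell(z),i-\ell)\,dz .$$

**Theorem 2.6.** *For all $D$, $i$ and $a>0$, we have $G(a\rho_\ell,i-\ell)\to0$ a.s. Moreover,*
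$$\lim_{N\to\infty}\mathbf P(H(D_N)<k_N+i)=\lim_{\ell\to\infty}\mathbf Ee^{-J_\ell(D,i)},\tag{2.3}$$
*and both limits exist.*

### 2.2 Proof of Theorem 1.1, admitting these results

By Proposition 2.3(i), $G(ar,i+j)=(1\pm\varepsilon)a^\alpha e^{-\theta j}G(r,i)$ whenever $G(r,i)<\eta$. Couple the ensembles in $D$ and $aD$ by dilation. Iterating this relation and using the first assertion of Theorem 2.6 gives, for all $a>0$ and $i\in\mathbb Z$,
$$J_\ell(aD,i)=(1+o(1))\,a^\alpha e^{-\theta i}J_\ell(D,0)\quad\text{a.s. as }\ell\to\infty.\tag{2.4}$$

Since $G(1,i)\to0$ as $i\to\infty$, relations (2.3) and (2.4) show that $J_\ell(\mathbb D,0)$ is tight. Let $Y$ be a limit point in law. Then $G(r,i)=1-\mathbf E\exp(-r^\alpha e^{-\theta i}Y)$. In other words,
$$G(r,i)=e^{-x}f(x),\qquad x=\theta i-\alpha\log r,\qquad f(x)=e^x\,\mathbf E\big[1-\exp(-e^{-x}Y)\big].$$
The function $f$ is nondecreasing, by concavity of $t\mapsto1-e^{-tY}$.

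Thus $J_\ell(D,0)=c_0Y_\ell(D)$. By Proposition 2.5, (2.3) and (2.4), there is $c\ge0$ such that, for all $D$ and $i$,
$$\mathbf P(H(D_N)<k_N+i)\to\mathbf E\exp(-ce^{-\theta i}Z(D)).\tag{2.5}$$
Let $i\to-\infty$. Proposition 2.1(iii) then shows that $c>0$ and that $Z(D)>0$ a.s.

Now define $m_N$, for all large $N$, by
$$\mathbf P(H(B_N)<k_N)=\mathbf E\exp\big(-Z(\mathbb D)e^{-\theta(k_N-m_N)}\big).$$
Along our subsequence, (2.5) gives $e^{-\theta(k_N-m_N)}\to c$. The theorem therefore holds along this subsequence, uniformity in $k$ following from monotonicity. The original sequence was arbitrary, so it holds along all $N$. Also $m_N-k_N$ is bounded, so $m_N\sim\nu\log N$. $\square$

For Corollary 1.2, place $D_N$ between two balls of radius comparable to $N$ and use Proposition 2.1(iii). Its last assertion follows by applying Theorem 1.1 to $(a\mathbb D,N)$ and to $(\mathbb D,aN)$.

## 3. Proof of Theorem 2.6, admitting Propositions 2.1–2.3 and Lemma 2.4

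Take $V=D_N$ and $k=k_N+i$, and use the coupling in (CN). By Carathéodory's kernel theorem, the rescaled conformal radii in $\mathcal G_\ell$ converge to $r_\ell(z)$ for almost every $z$. Let $d^*_\ell$ be the maximum of $d_U(x)$ over $U\in\mathcal G_\ell$ and $x\in U$. All limit points of $d^*_\ell/N$ lie in $[\rho_\ell/4,2\rho_\ell]$.

By (2.1) and Doob's inequality,
$$\mathbf P\Big(\max_{\ell<k}\Lambda_\ell(k+j)\ge1\Big)\le2u_V(k+j).\tag{3.1}$$
The right side is small for large $j$, uniformly in $N$.

**Step 1: the first assertion.** Let $E_\ell=\{g(d^*_\ell/2,k-\ell)>\frac12\}$, and fix $j$. By Proposition 2.1(iii), there is $m=m(j)$ such that $\lambda_{B}(k+j-\ell-m)\ge1$ on $E_\ell$, where $B$ is a ball of radius $d^*_\ell/2$.

Centre $B$ at a site realising $d^*_\ell$. With conditional probability at least $c_m>0$, the concentric ball of radius $d_\ell^*$ contains $m+2$ circuits of alternating colours around $B$. In that case $B$ lies in a member of $\mathcal G_{\ell+m}$, so $\Lambda_{\ell+m}(k+j)\ge1$.

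Hence, for fixed $\ell_0$ and large $N$, the probability that more than $nm$ of $E_0,\dots,E_{\ell_0}$ occur is at most $2u_V(k+j)+(1-c_m)^n$. Let $N$, $\ell_0$, $n$ and $j$ tend to infinity in this order. We find that, a.s., $G(\rho_\ell/10,i-\ell)>\frac12$ for only finitely many $\ell$. This holds for every $i$, so Proposition 2.1(iii) gives $G(a\rho_\ell,i-\ell)\to0$ for every $a$ and $i$.

**Step 2: every member of $\mathcal G_\ell$ has a small chance of reaching depth $k$.** We claim that, for every $\eta>0$,
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\mathbf P\Big(\max_{U\in\mathcal G_\ell}u_U(k-\ell)>\eta\Big)=0.\tag{3.2}$$
Regard each $\gamma\in\mathcal L_\ell$ as a loop of depth $m$ in its ancestor in $\mathcal G_{\ell-m}$. If it is small there, then $u_{U_\gamma}(k-\ell)\le g(d^*_{\ell-m},k-\ell)$, which Step 1 controls for each fixed $m$.

For the large loops, apply Proposition 2.2 with shift $j+m$, and then Lemma 2.4:
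$$\mathbf E\Big[\sum_{\gamma\text{ large}}u_{U_\gamma}(k-\ell)\,\Big|\,\mathcal F_{\ell-m}\Big]\le Ce^{2\theta(j+m)}e^{-3\theta m}\Lambda_{\ell-m}(k+j)+o(1).$$
The errors $o_U$ sum to $o(1)$ because the sets $U$ are disjoint. Choosing $j$ large in (3.1), and then $m$ large, proves (3.2).

**Step 3: conclusion.** When the maximum in (3.2) is at most a suitable $\eta$, Proposition 2.3(ii) gives
$$\Lambda_\ell(k)=(1\pm2\varepsilon)\,c_0\sum_{U\in\mathcal G_\ell}\int_Ur_U(x)^{-2}g(r_U(x),k-\ell)\,dx+o(1).$$
After rescaling, the integrand is bounded, by Proposition 2.1(iv). The variable $r_\ell(z)$ has a density, so it is a.s. a continuity point of $G(\cdot,i-\ell)$. By dominated convergence, $c_0$ times the sum tends to $J_\ell(D,i)$.

Since $\mathbf P(H(V)<k)=\mathbf Ee^{-\Lambda_\ell(k)}$, we obtain
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\big|\mathbf P(H(V)<k)-\mathbf Ee^{-J_\ell(D,i)}\big|=0 .$$
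The first term does not depend on $\ell$, and the second does not depend on $N$. This proves (2.3). $\square$

## 4. Estimates on the tail of $H$

### 4.1 Counting loops

Let $\chi(x,r)$ be the maximal number of disjoint monochromatic paths of diameter at least $r/4$ in $\mathbb D(x,10r)$. The following fact goes back to Aizenman [4].

**Lemma 4.1.** *For every $a>0$, $\sup_{r\ge1}\mathbf Ee^{a\chi(x,r)}<\infty$.*

*Proof.* Each such path crosses one of boundedly many annuli with radii $r/100$ and $r/50$. Cut such an annulus into $J$ concentric annuli, which are independent. The middle circle of each is covered by $CJ$ discs of radius comparable to its width. By RSW and BK, the numbers of disjoint arms from these discs have geometric tails, and they split into boundedly many independent families.

So a thin annulus has $n$ disjoint crossings with probability at most $C_Je^{-cn}$, where $c$ does not depend on $J$. The whole annulus has them with probability at most $C_J^Je^{-cJn}$. This holds for $r\ge CJ$, and $\chi$ is bounded for smaller $r$. Take $J$ large. $\square$

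For $\varrho\ge1$ and any site $x$, let $n_m(x,\varrho)$ be the number of loops $\gamma\in\mathcal L_m(V)$ with $|\gamma|\ge\varrho$ that meet $\mathbb D(x,2\varrho)$.

**Lemma 4.2.** *If $0<\vartheta<\psi(s)$, there is $C$ such that, for all $V,x,\varrho,m$,*
$$\mathbf En_m(x,\varrho)\le Ce^{-\vartheta m}\big(1+d_V(x)/\varrho\big)^s .$$

*Proof.* Let $R_j=2b^j\varrho$, where $b$ is a large constant, and let $n$ be the first index with $R_n\ge d_V(x)$. If $n_m(x,\varrho)>0$, there are $m$ nested loops of diameter at least $\varrho$, each meeting or surrounding $\mathbb D(x,R_0)$. Those that surround this disc come within distance $R_n$ of $x$.

So each of the $m$ loops does one of three things: it meets $\mathbb D(x,R_0)$; it surrounds $x$ and passes within distance $2$ of a circle of radius $R_j$, $j\le n$; or it surrounds $x$ between two consecutive such circles. The sites just inside distinct loops form disjoint monochromatic sets. Therefore
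$$n_m(x,\varrho)\le\chi'\,\mathbf 1\Big\{\chi'+\sum_{j\le n}\chi_j+\sum_{j<n}\tau_j\ge m\Big\}.$$
Here $\chi'=C+\chi(x,\varrho)$. The variable $\chi_j\le C+\chi(x,R_j)$ counts paths in the annulus with radii $R_j/2$ and $2R_j$. The variable $\tau_j$ is the maximal number of nested circuits of alternating colours between radii $R_j$ and $R_{j+1}$. The $\chi_j$ are independent, and so are the $\tau_j$.

Choose $s'<s$ and $p>1$ with $p\vartheta<\psi(s')$. For $\mathrm{CLE}_6$ in $\mathbb D$, (SSW) gives $\mathbf P(r_m(0)\ge\epsilon)\le\epsilon^{-s'}e^{-\psi(s')m}$. Hence (CN) gives $\mathbf Ee^{p\vartheta\tau_j}\le Cb^{s'}$ for $j\ge j_0(b)$, with uniform integrability supplied by Lemma 4.1.

Markov's and Hölder's inequalities now yield $\mathbf En_m\le C_be^{-\vartheta m}(Cb^{s'})^n$, where $C$ does not depend on $b$. Choose $b$ so that $Cb^{s'}\le b^s$. $\square$

Write $y=\log(1+d_V(x)/\varrho)$. We have $\psi(s_*\pm h)=\theta\pm h/\nu+O(h^2)$. So for all $\varepsilon_1,\varepsilon>0$ there are $C$ and $\kappa=\kappa(\varepsilon)>0$ such that
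$$\mathbf En_m(x,\varrho)\le Ce^{s_*y-\theta m}\times\begin{cases}e^{\varepsilon_1m}&\text{always},\\ e^{-\kappa(y+m)}&\text{if }|y-m/\nu|\ge\varepsilon m/2.\end{cases}\tag{4.1}$$
We call $\gamma\in\mathcal L_m(V)$ *$\varepsilon$-regular* if $\big|\log(\operatorname{dist}(\gamma,V^c)/|\gamma|)-m/\nu\big|\le\varepsilon m$.

**Lemma 4.3.** *Let $s,\varepsilon>0$. For every large integer $m_0$, with $b=e^{m_0\psi'(s)}$, there are $\eta_0\in(0,\frac12)$ and $R_0$ such that, for all $r\ge R_0$ and all $k$,*
$$g(br,k+m_0)\ge\min\big\{\eta_0,\ b^{s+2-\varepsilon}e^{-\psi(s)m_0}g(r,k)\big\}.$$

*Proof.* Place $M\asymp b^2$ disjoint balls $B_r(x_i)$ with $|x_i|<br/2$. Let $A_i=\{H(B_r(x_i))\ge k\}$, and put $u=g(r,k)$. Let $E_i$ be the event that $B_{br/2}(x_i)$ contains $m_0+2$ circuits of alternating colours around $B_r(x_i)$.

By Cramér's theorem, Koebe's theorem and (CN), $p=\mathbf P(E_i)\ge b^{s-\varepsilon/2}e^{-\psi(s)m_0}$ for large $r$. The events $A_i$ and $E_i$ are independent, and together they imply $H(B_{br})\ge k+m_0$. Hence $g(br,k+m_0)$ is at least both $pu$ and $Mpu-M^2u^2/2$. The second bound is at least $Mpu/2$ if $u\le p/M$. Otherwise the first is at least $p^2/M$. $\square$

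### 4.2 Small and large loops

Below, $\varrho$ runs over $1,2,4,\dots$. A small loop with $\varrho\le|\gamma|<2\varrho$ is counted in $n_m(x,\varrho)$ for each of the at least $c\varrho^2$ sites $x$ within distance $\varrho$ of it. For these sites, $d_V(x)\ge99\varrho$ and $U_\gamma\subset B_{3\varrho}(x)$. Thus
$$\mathbf E\sum_{\gamma\in\mathcal L_m\text{ small}}u_{U_\gamma}(k)\le C\sum_{x\in V}\ \sum_{\varrho\le d_V(x)/99}\varrho^{-2}\,\mathbf En_m(x,\varrho)\,g(3\varrho,k).\tag{4.2}$$
For a subfamily of loops, only the corresponding pairs $(x,\varrho)$ are needed. In particular, for large $m$, loops that are not $\varepsilon$-regular fall under the second case of (4.1).

We also have
$$I_V(k):=\sum_{x\in V}d_V(x)^{-2}g(d_V(x)/4,k)\le C\lambda_V(k).\tag{4.3}$$
To see this, take a maximal family of disjoint discs $\mathbb D(w,d_V(w)/10)$, $w\in V$. The disc of any $x\in V$ meets one of these, and then $d_V(x)/d_V(w)\in[\frac9{11},\frac{11}9]$. So $I_V(k)\le C\sum_wg(d_V(w)/2,k)$. The balls $B_{d_V(w)/2}(w)$ split into boundedly many disjoint families, and (2.2) applies to each family.

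*Proof of Lemma 2.4.* Fix a deterministic large loop $\gamma$, and a site $x\notin V$ within distance $101|\gamma|$ of it. A loop of $V$ whose interior meets that of $\gamma$ must meet $\mathbb D(x,102|\gamma|)$. Since $\psi$ is unbounded, Lemma 4.2 shows that such a loop, of depth $m$ and diameter at least $|\gamma|$, exists with probability at most $q=Ce^{-\vartheta m}$. We may assume $q\le\frac12$, by (2.2).

Take $J=\lfloor1/(2q)\rfloor$ independent configurations in $V$. Discard a large loop of depth $m$ if its interior meets that of a loop of depth $m$, at least as large, in another configuration. Given its own configuration, each loop is kept with probability at least $\frac12$. The kept loops have disjoint interiors. So (2.2) gives $\frac J2\,\mathbf E\sum_{\gamma\text{ large}}\lambda_{U_\gamma}(k)\le\lambda_V(k)$. $\square$

### 4.3 Proof of Proposition 2.1

We may increase $\vartheta$ and $\beta$. Recall that $\psi(s)/(s+2)<\theta/\alpha$ for $s<s_*$. We can therefore choose $s<s_*$ close to $s_*$, $p\in(1,2)$ and $\vartheta_1$ such that
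$$\vartheta=\psi(s),\qquad\beta<s+2,\qquad p\beta>\alpha,\qquad p\vartheta<\vartheta_1<\theta .$$
Set $\tilde u_V(k)=\sum_{j\ge0}e^{\vartheta j}u_V(k+j)$, and define $\tilde g$ likewise.

Apply Lemma 4.3 with $\varepsilon=s+2-\beta$. If $g(R,k)<\eta_0$ and $R_0\le r\le R/b$, the minimum in that lemma equals its second term at every level $k+j$. Summing over $j$ gives $b^\beta\tilde g(r,k)\le\tilde g(br,k)$. By iteration,
$$\tilde g(r,k)\le C(r/R)^\beta\,\tilde g(R,k)\qquad\text{if }r\le R\text{ and }g(R,k)<\eta_0.\tag{4.4}$$

Next, if $u_V(k)<\eta_0$, then
$$\mathbf E\sum_{U\in\mathcal G_m}\tilde u_U(k)^p\le Ce^{-\vartheta_1m}\,\tilde u_V(k)^p.\tag{4.5}$$
For large loops, this follows from $\tilde u_U\le\tilde u_V$ and Lemma 2.4. For small loops, argue as for (4.2), and use Lemma 4.2 with exponent $s_*$ together with (4.4). The sum over $\varrho$ is geometric because $p\beta>\alpha$. It leaves
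$$Ce^{-\vartheta_1m}\sum_xd_V(x)^{-2}\tilde g(d_V(x)/4,k)^p,$$
and (4.3) concludes.

**The steepness inequality.** We claim that there are $m$ and $c,w_0\in(0,1)$ such that, for all $V$ and $k$,
$$u_V(k-m)\ge F(\tilde u_V(k)),\qquad F(w)=cw\big(1-(w/w_0)^{p-1}\big).\tag{4.6}$$
We choose $m$ large, then $w_0<\eta_0$ small, then $c$ small, and argue by induction on $k$. Write $w=\tilde u_V(k)$. We may assume that $w<w_0$ and $u_V(k-m)<cw$, since otherwise (4.6) is immediate.

Suppose first that $k\le2m$. Then $u_V(2m)<w_0$. For small $w_0$, this bounds $\max d_V$, and hence $H(V)$, in terms of $m$. So $w\le C_mu_V(k)$, which gives (4.6) for small $c$.

Now let $k>2m$, and put $w_U=\tilde u_U(k-m)$ for $U\in\mathcal G_m$. Our assumption gives $\tilde u_V(k-m)\le Ce^{\vartheta m}w$. A union bound, (2.2) and (4.5) give, respectively,
$$w\le\mathbf E\sum_Uw_U,\qquad\sum_Uw_U\le Ce^{\vartheta m}w,\qquad\mathbf E\sum_Uw_U^p\le Ce^{(p\vartheta-\vartheta_1)m}w^p\le\tfrac12w^p .$$
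The last inequality is what fixes $m$.

Let $S=\sum_UF(w_U)_+$. The induction hypothesis gives $u_U(k-2m)\ge F(w_U)_+$. By (2.1),
$$u_V(k-m)\ge\mathbf E[1-e^{-S}]\ge\mathbf ES-\mathbf ES^2\ge cw-\tfrac c2w(w/w_0)^{p-1}-C_mc^2w^2 .$$
This is at least $F(w)$ if $w_0\le1/(2C_m)$, which proves (4.6).

**Parts (i) and (ii).** Choose $w_1>0$ such that $F(w)\ge cw/2$ on $[0,w_1]$. Let $k'$ be the first integer with $\tilde u_V(k')\le w_1$. By (4.6), $\tilde u_V(k)\le C'u_V(k)$ for all $k\ge k'-m$.

In particular $u_V(k'-1)>w_1/C'$. So $u_V(k)\le w_1/C'$ implies $k\ge k'$, and hence $\tilde u_V(k)\le C'u_V(k)$. This proves (i). Combined with (4.4), it proves (ii).

**Part (iii).** Suppose $g(R,k)\ge\varepsilon$, and let $t\ge2$. By Lemma 4.2 there is $m\le C\log(t/\varepsilon)$ such that, with probability at least $1-\varepsilon/2$, no loop of depth $m$ in $B_R$ has diameter $R/(3t)$ or more. Each smaller loop lies in one of $Ct^2$ fixed balls of radius $R/t$. Thus $g(R/t,k-m)\ge c\varepsilon t^{-2}$.

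By (i), $g(R/t,k-L)>\eta$ for some $L\le C\log(t/\varepsilon)$. Packing balls of radius $R/t$ into $B_{\varepsilon R}$ gives, for $t\ge C/\varepsilon$,
$$1-g(\varepsilon R,k-L)\le(1-\eta)^{c\varepsilon^2t^2}.$$
This proves the first assertion and the bound on the lower tail. The first assertion implies $g(R,k_R+C)\le\eta$, so the upper tail follows from (i).

**Part (iv).** Lemma 4.2 with $\varrho=1$ gives $g(R,m)\le CR^\alpha e^{-\vartheta m}$ for every $\vartheta<\theta$. Hence $k_R\le(\nu+o(1))\log R$.

For $s<s_*$ we have $\psi(s)/\psi'(s)<s+2$. So the factor multiplying $g(r,k)$ in Lemma 4.3 is at least $1$ when $\varepsilon$ is small. Iteration gives $g(b^nr,k_r+nm_0)\ge\eta_0$. Taking $s$ close to $s_*$ and using (iii), we get for every $\varepsilon>0$
$$k_R\ge k_r+(\nu-\varepsilon)\log(R/r)-C_\varepsilon,\qquad R\ge r\ge1.$$
This proves $k_R\sim\nu\log R$. It also shows that $g(c_iN,k_N+i)\le\eta$ for some $c_i>0$, and then (ii) gives the last assertion. $\square$

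### 4.4 Proof of Proposition 2.2

It suffices to find one $j\ge1$, depending only on $\vartheta$, such that $u_V(k)\le e^{\vartheta j}u_V(k+j)+o_V$. The general case follows by iteration and monotonicity.

Fix $s>s_*$ with $\psi(s)<\vartheta$, and take $\varepsilon$ small compared with $\vartheta-\psi(s)$ and $1/\psi'(s)-\nu$. Let $m_0$ and $b$ be as in Lemma 4.3. For a large integer $n_0$, put
$$t=n_0\log b,\qquad M=\lfloor(1+2\varepsilon)\nu t\rfloor,\qquad j=n_0m_0-M .$$
Then $j\ge ct$, with $c>0$ independent of $\varepsilon$. The factor in Lemma 4.3 is now at most $1$. Iterating that lemma and using $\nu\psi(s)\le s+2$ gives
$$g(r,k'-M)\le\eta_0^{-1}e^{\psi(s)j+C\varepsilon t}\,g(e^tr,k'+j),\qquad r\ge R_0.\tag{4.7}$$
If $k'\ge k/2$ and $N$ is large, this also holds for $r<R_0$, since the left side then vanishes.

Let $W$ be any lattice domain. The pairs $(x,\varrho)$ arising from $\varepsilon$-regular loops of $\mathcal L_M(W)$ satisfy $3\varrho\le e^{-t}d_W(x)/4$. By (4.1) they also satisfy $\varrho^{-2}\mathbf En_M(x,\varrho)\le e^{C\varepsilon t}d_W(x)^{-2}$. So (4.2), (4.7) and (4.3) give, for large $n_0$ and $k'\ge k/2$,
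$$\mathbf E\sum_{\gamma\in\mathcal L_M(W)\text{ regular}}u_{U_\gamma}(k'-M)\le\tfrac1{16}e^{\vartheta j}\lambda_W(k'+j).\tag{4.8}$$

We now show that a deep site lies in many regular loops. Let $n=\lfloor(k-1)/M\rfloor$, and consider $\ell\in\{0,M,\dots,(n-1)M\}$. For a site $x$ in some $W\in\mathcal G_\ell$, put $d_\ell(x)=d_W(x)$, and put $d_\ell(x)=0$ if there is no such $W$. Call $\ell$ *bad for $x$* if the loop of $\mathcal L_M(W)$ around $x$ is not $\varepsilon$-regular in $W$.

If this loop $\gamma$ satisfies $\varrho\le\min(|\gamma|,2d_\ell(x))<2\varrho$, then it is counted in $n_M(x,\varrho)$, and $d_{\ell+M}(x)\le2\varrho$. Summing (4.1) over $\varrho$, we find $\kappa>0$ such that, for large $n_0$,
$$\mathbf E\Big[d_{\ell+M}(x)^{s_*}e^{\kappa M\mathbf 1\{\ell\text{ bad for }x\}}\,\Big|\,\mathcal F_\ell\Big]\le e^{-\theta M+\kappa M/8}\,d_\ell(x)^{s_*}.$$
A site of depth at least $k$ has $d_{nM}(x)\ge\frac12$. So the probability that some such site has at least $n/4$ bad indices is at most
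$$C|V|(KN)^{s_*}e^{-\theta nM-\kappa nM/8}.$$
This is $o_V$, because $\theta k\sim\alpha\log N$.

Let $E_\ell$ be the event that some $W\in\mathcal G_\ell$ contains a regular loop $\gamma$ of depth $M$ that surrounds a site of depth at least $k$ in $V$. Averaging over the first $\lfloor n/2\rfloor$ indices, we find a deterministic $\ell\le k/2$ with $\mathbf P(E_\ell)\ge\frac13u_V(k)-o_V$.

By (4.8), $\Lambda_\ell(k+j)\ge16e^{-\vartheta j}\mathbf P(E_\ell\mid\mathcal F_\ell)$. Since $16e^{-\vartheta j}\le1$, (2.1) gives $u_V(k+j)\ge8e^{-\vartheta j}\mathbf P(E_\ell)$. $\square$

## 5. Proof of Proposition 2.3

Give every simple loop $\gamma$ of the hexagonal lattice an adjacent site $x_\gamma$ as its root, in a translation covariant way. Put
$$t_R(\gamma)=\log(R/|\gamma|),\qquad\Xi_m(t)=\min_s\big(st-m\psi(s)\big).$$
The next lemma is proved in Appendix A.

**Lemma 5.1.** *There is a positive translation invariant function $\mu$ of loops with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that, for every large $m$, every $K$ and all large $N$,*
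$$\mathbf P(\gamma\in\mathcal L_m(V))=(1\pm\varepsilon)\,\mu(\gamma)\,m^{-1/2}e^{\Xi_m(t)},\qquad t=t_{r_V(x_\gamma)}(\gamma),$$
*whenever $V\subset B_{KN}$, $r_V(x_\gamma)\ge N/K$ and $|t-m/\nu|\le\delta m$.*

Fix $\varepsilon$. By decreasing $\delta$, we may assume that for large $m$, for $j\in\{0,1\}$, and for $t$ and $t+h$ in this window,
$$|\Xi_{m+j}(t+h)-\Xi_m(t)-s_*h+\theta j|\le\varepsilon(|h|+j).\tag{5.1}$$
We choose $m$ large and then $\eta$ small.

**Step 1: expansion over one generation.** Let $u_V(k)\le\eta$. By Proposition 2.2, $\lambda_V(k-m)$ is as small as we wish for large $N$. Also, for any $\varepsilon_1>0$,
$$\lambda_V(k-m)\le Ce^{(\theta+\varepsilon_1)m}u_V(k)+o_V,\tag{5.2}$$
where $C$ does not depend on $m$. Since $\Lambda_m(k)\le\lambda_V(k-m)$, we can linearise (2.1):
$$u_V(k)=(1\pm\varepsilon)\sum_\gamma\mathbf P(\gamma\in\mathcal L_m(V))\,u_{U_\gamma}(k-m).\tag{5.3}$$

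Any loops from the following four families can be removed from this sum, at a cost of $\varepsilon u_V(k)+o_V$. In the last three cases we use (4.1), (4.2) and Proposition 2.1(ii) with $\beta>3$ close to $\alpha$.

1. *Large loops.* Use Lemma 2.4 and (5.2).
2. *Small loops that are not $\delta/8$-regular.* They contribute at most $Ce^{-(\theta+\kappa)m}I_V(k-m)$. Use (4.3) and (5.2).
3. *Small loops within distance $2\zeta N$ of $V^c$.* By Proposition 2.1(iv), they contribute at most $C_{m,i}\,\zeta|V|/N^2$. We let $\zeta\to0$ after $N\to\infty$.
4. *When $V=B_R$, small loops within distance $Ce^{-\delta m/8}R$ of $V^c$.* They contribute at most $Ce^{-(\theta-\varepsilon_1)m}e^{-\delta m/8}g(R,k-m)$. Use (5.2).

**Step 2: general domains.** Define
$$\Phi(R)=\sum_{\gamma:\ x_\gamma=0,\ |t_R(\gamma)-m/\nu|\le\delta m/2}\mu(\gamma)\,m^{-1/2}e^{\Xi_m(t_R(\gamma))}\,u_{U_\gamma}(k-m).$$
In (5.3), keep the loops with $r_V(x_\gamma)\ge\zeta N$ and $|t_{r_V(x_\gamma)}(\gamma)-m/\nu|\le\delta m/2$. All other loops belong to the first three families. Lemma 5.1 gives
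$$u_V(k)=(1\pm C\varepsilon)\sum_{x:\ r_V(x)\ge\zeta N}\Phi(r_V(x))+o_V.\tag{5.4}$$

**Step 3: balls.** Propositions 2.1(iii) and 2.2 show that if $g(R,k)$ is small, then so is $g(4R,k)$ for large $N$. We can therefore apply Step 1 to $V=B_{aR}$, with $(k+j,m+j)$ in place of $(k,m)$. The factors $u_{U_\gamma}(k-m)$ are unchanged.

This time, keep the translates of the loops in $\Phi(R)$ whose root $x$ satisfies $r_V(x)\ge e^{-\delta m/4}R$. They lie in the window of Lemma 5.1, and all other loops belong to the four families. By Lemma 5.1 and (5.1),
$$g(aR,k+j)=(1\pm C\varepsilon)\,e^{-\theta j}\,\Phi(R)\sum_x\big(r_V(x)/R\big)^{s_*\pm\varepsilon}+o(1).$$
The conformal radius of $a\mathbb D$ at $z$ is $a(1-|z/a|^2)$, and the integral of its $s_*$-th power is $a^\alpha/c_0$. Hence
$$g(aR,k+j)=(1\pm C\varepsilon)\,\frac{2}{\sqrt3\,c_0}\,a^\alpha e^{-\theta j}R^2\,\Phi(R)+o(1).\tag{5.5}$$

Comparing (5.5) with its case $a=1$, $j=0$ proves (i).

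For (ii), substitute that case into (5.4). This is allowed because $g(d_V(x),k)\le u_V(k)\le\eta$, so that $g(r_V(x),k)$ is small. By Proposition 2.1(iv), the sites with $r_V(x)<\zeta N$ add at most $C\zeta|V|/N^2$ to the integral in (ii). $\square$

## Appendix A. Annulus probabilities

For a set $F$, let $F^h$ be its $h$-neighbourhood. The first lemma adapts the lowest-crossing argument of [16, Appendix A].

**Lemma A.1.** *Let $A$ and $F$ be connected sets of sites, one of which contains $B_{KN}^c$. Suppose their diameters and their distance are at least $N/K$. The probability that a blue path joins $A$ to $F^{\eta N}$, while none joins $A$ to $F$, tends to $0$ as $N\to\infty$ and then $\eta\to0$. The convergence is uniform in $A$ and $F$.*

*Proof.* Let $\sigma$ be a shortest segment from $A$ to $F$, ending at $y$. By RSW, if $\rho$ is small then with high probability no blue path joins $A$ to $\mathbb D(y,\rho N)$. We work on this event.

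Consider the component of the complement of $A\cup\sigma\cup F^{\eta N}$ that borders both $A\cup\sigma$ and $F^{\eta N}$. It is simply connected, so its crossings between these two sets are ordered from left to right. Let $\pi_1$ be the leftmost blue crossing, let $\pi_2$ be the leftmost one disjoint from $\pi_1$ and to its right, and so on. Every blue crossing meets some $\pi_j$.

A blue path from $A$ to $F^{\eta N}$ ends with a crossing. It therefore meets some $\pi_j$, which must avoid $\mathbb D(y,\rho N)$. The endpoint $q$ of such a $\pi_j$ is at distance at least $\rho N/3$ from $A\cup\sigma$, because $\sigma$ is a shortest segment. By Lemma 4.1, the expected number of such $\pi_j$ is at most $C(\rho,K)$.

Given $\pi_1,\dots,\pi_j$, the sites to the right of $\pi_j$ and those in $F^{\eta N}$ are unexplored. Both $\pi_j$ and $F$ cross the dyadic annuli around $q$ with radii between $2\eta N$ and $\rho N/3$. By RSW, each of these annuli independently contains an unexplored blue path from $\pi_j$ to $F$ with probability at least $c$. So the probability that some such $\pi_j$ is not joined to $F$ is at most $C(\rho,K)(\eta/\rho)^c$. $\square$

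For a connected set $A\subset V$, let $\tau_V(A)$ be the least number of colour changes on a path that starts next to $A$, avoids $A$, and ends in $V^c$. It does not depend on the colours in $A$. By duality, $\tau_V(A)\ge m$ if and only if $V\setminus A$ contains $m$ nested circuits around $A$, of alternating colours, the outermost being yellow.

For a nondegenerate continuum $A\ni0$, let $p_m(A)=\mathbf P(A\subset\mathcal U_m(0))$ for $\mathrm{CLE}_6$ in $\mathbb D$.

**Lemma A.2.** *Let $V_N\subset B_{KN}$ be lattice domains such that $V_N/N\to\Omega$ in the Carathéodory sense at $0$. Let $A_N\ni0$ be connected, with $A_N/N\to A\subset\Omega$ in the Hausdorff metric. If $\phi:\mathbb D\to\Omega$ is conformal and $\phi(0)=0$, then*
$$\mathbf P(\tau_{V_N}(A_N)\ge m)\to p_m(\phi^{-1}A).$$

*Proof.* Construct the circuits greedily from the outside. If the next circuit comes close to $A_N$, then a path of the opposite colour joins the previous circuit to a neighbourhood of $A_N$, but not to $A_N$. By Lemma A.1 and induction, with high probability the first $m$ circuits, when they exist, stay at distance $\eta N$ from $A_N$.

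The greedy construction from the inside gives the same conclusion for $V_N^c$. We may therefore replace $A_N$ by $A_N^{\eta N}$, and $V_N$ by the discretisation of $\phi(\rho\mathbb D)$. The error vanishes as $\rho\to1$ and then $\eta\to0$.

By (CN) in the Jordan domain $\phi(\rho\mathbb D)$, the limit points of the new probability lie between
$$p_m\big(\rho^{-1}\phi^{-1}(A^{2\eta})\big)\quad\text{and}\quad p_m\big(\rho^{-1}\phi^{-1}(A^{\eta/2})\big).$$
For $\rho$ close to $1$, both are at most $p_m(\phi^{-1}A)$. Both tend to this value because $\mathcal U_m(0)$ is open. $\square$

We record three consequences. First, $p_m$ is continuous in the Hausdorff metric, by a diagonal argument. Second, $p_m(A)\to0$ as $A$ approaches $\partial\mathbb D$, by RSW. Third, for every univalent $\phi$ on $\mathbb D$ with $\phi(0)=0$ and $\phi'(0)=1$,
$$p_b(\phi^{-1}A)\le(C/\operatorname{diam}A)^{cb}.\tag{A.1}$$
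Indeed, each of the $b$ circuits must cross the annulus with radii $1$ and $\operatorname{diam}A/2$, and RSW and BK apply. Unbounded domains are handled by exhaustion. We set $p_b(\phi^{-1}A)=0$ when $A\not\subset\phi(\mathbb D)$.

**Lemma A.3.** *There is a continuous function $\omega>0$ on the continua $A\ni0$ of diameter $1$ such that, uniformly in $A$,*
$$p_m(e^{-t}A)\sim\omega(A)\,m^{-1/2}e^{\Xi_m(t)}\qquad\text{as }m\to\infty\text{ and }t/m\to1/\nu.$$

*Proof.* Fix $b$ with $cb>s_*+1$ in (A.1), and put $n=m-b$. Write the normalised conformal map from $\mathbb D$ onto $\mathcal U_n(0)$ as $e^{-S_n}\phi_n$, where $S_n=T_1+\dots+T_n$ and $\phi_n'(0)=1$. This map is a composition of $n$ i.i.d. maps.

Let $s$ solve $m\psi'(s)=t$, so that $s\to s_*$. Let $\mathbf Q_s$ weight the $j$-th map by $e^{\psi(s)-sT_j}$. The Markov property gives
$$p_m(e^{-t}A)=e^{st-n\psi(s)}\,\mathbf Q_s\big[F(t-S_n,\phi_n)\big],\qquad F(y,\phi)=e^{-sy}p_b\big(\phi^{-1}(e^{-y}A)\big).$$
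The function $F$ is jointly continuous in $(s,y,\phi,A)$, and $(\phi,A)$ ranges over a compact space. By (A.1), $F\le Ce^{-c|y|}$.

Let $\phi_{n,l}$ be the normalised composition of the last $l$ maps. By Koebe's distortion theorem, $\phi_n-\phi_{n,l}=O(e^{-(S_n-S_{n-l})})$ on compact sets. In particular, under $\mathbf Q_{s_*}$ the law of $\phi_{n,l}$ converges as $l\to\infty$ to that of some $\phi_\infty$.

The sum $S_{n-l}$ is independent of the last $l$ maps, and its mean is $t+O(l)$. It has a density bounded by $C/\sqrt n$ and satisfies the local limit theorem, uniformly for $s$ near $s_*$. Letting $n\to\infty$ and then $l\to\infty$, we get
$$\sqrt n\,\mathbf Q_s[F(t-S_n,\phi_n)]\to\big(2\pi|\psi''(s_*)|\big)^{-1/2}\int_{\mathbb R}\mathbf Q_{s_*}[F(y,\phi_\infty)]\,dy,$$
uniformly in $A$. The limit is continuous in $A$, and it is positive because $F>0$ for large $y$. $\square$

*Proof of Lemma 5.1.* Let $A_\gamma$ be the set of sites enclosed by or adjacent to $\gamma$. Let $n(\gamma)$ be the number of sites adjacent to $\gamma$.

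When $\gamma$ is a loop of the configuration, the sites just outside it have depth $\tau_V(A_\gamma)$ or $\tau_V(A_\gamma)+1$. The parity of this depth is determined by their colour. Hence
$$\mathbf P(\gamma\in\mathcal L_m(V))=2^{-n(\gamma)}\,\mathbf P\big(\tau_V(A_\gamma)\in\{m-2,m-1\}\big).$$

Place the root at $0$, and let $\phi$ be the conformal map from $\mathbb D$ onto its component of $V$, with $\phi(0)=0$ and $\phi'(0)>0$. For fixed $m$ and $K$, Lemma A.2 and compactness show that the last probability equals $(p_{m-2}-p_m)(\phi^{-1}A_\gamma)+o(1)$, uniformly in $V$ and $\gamma$.

By Koebe's theorem, the set $e^t\phi^{-1}A_\gamma$ is within distance $O(e^{-t})+o(1)$ of $A_\gamma/\operatorname{diam}A_\gamma$. Also $\Xi_{m-2}(t)-\Xi_m(t)\to2\theta$ as $t/m\to1/\nu$. Lemma A.3 now gives the result with
$$\mu(\gamma)=2^{-n(\gamma)}(e^{2\theta}-1)\,\omega\big((A_\gamma-x_\gamma)/\operatorname{diam}A_\gamma\big).\qquad\square$$

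## Appendix B. Proof of Proposition 2.5

We use the truncation and change of measure of Lyons [12] and Biggins and Kyprianou [6].

**Existence.** For fixed $z$, weight the law of the ensemble by $e^{\theta n}(r_n(z)/r_0(z))^{s_*}$. Then $X_n(z)$ becomes a centred random walk with finite variance. Let $h$ be its renewal function, normalised so that $h(x)\sim x$. It is harmonic for the walk killed below $0$. For $a>0$, define
$$W_n=\int_De^{\theta n}r_n^{s_*}dz,\qquad Z^a_n(dz)=h(X_n+a)\,\mathbf 1\{\min_{j\le n}X_j\ge-a\}\,e^{\theta n}r_n^{s_*}dz .$$
Both $W_n$ and $Z_n^a(D)$ are nonnegative martingales.

If $X_n(z)<-a$ for some $z$, then Koebe's theorem gives $W_n\ge ce^a$. By Doob's inequality, the event $\Omega_a=\{X_n(z)\ge-a\text{ for all }n,z\}$ has probability tending to $1$ as $a\to\infty$. A centred walk eventually goes below $-a$, so $\mathbf E[W_n;\Omega_a]\to0$. Hence $W_n\to0$ a.s.

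It follows that $Z(D)$ exists and equals $\lim_nZ_n^a(D)$ on $\Omega_a$. The scaling relation also follows, since a dilation shifts $X_n$ by a constant.

**Uniform integrability.** Let $\mathbf Q$ be the finite measure on pairs consisting of a point $z$ and an ensemble, which agrees with $Z^a_n(dz)\,\mathbf P$ on the first $n$ generations. Under $\mathbf Q$, $X_n(z)+a$ is the walk conditioned to stay nonnegative. Let $\mathcal S$ be the $\sigma$-field generated by $z$ and the children of all the domains $\mathcal U_n(z)$. Given $\mathcal S$, the children not containing $z$ carry ordinary independent ensembles.

For $x\ge-a$ we have $h(x+a)e^{-x}\le C_ae^{-2x/\alpha}$. So, for $\ell\ge n$,
$$\mathbf Q\big[Z^a_\ell(\mathcal U_n(z))\mid\mathcal S\big]\le C_a\Sigma_n,\qquad\Sigma_n=\sum_{k\ge n}e^{2\theta k/\alpha}\operatorname{area}(\mathcal U_k(z)).\tag{B.1}$$

We claim that $\Sigma_0<\infty$ $\mathbf Q$-a.e. Uniformise $\mathcal U_{i-1}(z)$ by $\mathbb D$, sending $z$ to $0$. Call $i$ *good* if the image of $\mathcal U_i(z)$ lies in $\mathbb D(0,\frac12)$. Before conditioning, these events are i.i.d., and they have positive probability by RSW.

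Put $j=k-\lceil k^{1/8}\rceil$. By Cauchy–Schwarz, the $\mathbf Q$-measure of the event that $(j,k]$ contains no good index is at most $C\sqrt k\,e^{-ck^{1/8}}$.

We also use the ballot estimate of [3]: a centred walk of finite variance started at $x\ge0$ stays nonnegative for $j$ steps and ends below $v$ with probability at most $C(1+x)(1+v)^2j^{-3/2}$. It gives $\mathbf Q(X_j\le j^{1/7})\le Cj^{-15/14}$.

By Borel–Cantelli, for all large $k$ there is a good index in $(j,k]$, and $X_j>j^{1/7}$. Koebe's theorem then gives $\operatorname{area}(\mathcal U_k(z))\le Cr_j(z)^2$. So the $k$-th term of $\Sigma_0$ is at most
$$C\exp\Big(-\tfrac2\alpha\big(j^{1/7}-\theta(k-j)\big)\Big),$$
which is summable. This proves the claim.

By (B.1), $\mathbf E[Z^a_\ell(D);Z_\ell^a(D)>t]\le\mathbf Q[1\wedge C_a\Sigma_0/t]$. Thus $(Z_\ell^a(D))_\ell$ is uniformly integrable. Moreover, summing over the domains $U$ of generation $n$,
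$$\delta_n:=\sup_{\ell\ge n}\mathbf E\sum_UZ_\ell^a(U)\big(1\wedge Z^a_\ell(U)\big)\le\mathbf Q[1\wedge C_a\Sigma_n]\to0.\tag{B.2}$$

**Convergence of $Y_\ell$.** From any starting point, the conditioned walk divided by $\sqrt\ell$ converges in law to a fixed multiple $\mathcal R$ of a three-dimensional Bessel process at time $1$ [10].

In particular, for $D=\mathbb D$, the variable $Z^a_\ell(\{\sqrt\ell\le X_\ell\le2\sqrt\ell\})$ has mean bounded away from $0$. By uniform integrability, it exceeds some $c>0$ with probability at least $c$. Multiplied by $cf(\sqrt\ell)/\sqrt\ell$, it is at most $Y_\ell(\mathbb D)$. Tightness therefore gives $f(x)\le C(1+x_+)$.

By Helly's theorem, along a subsequence, $f(\sqrt\ell\,y)/\sqrt\ell$ converges to a nondecreasing function $f_\infty(y)$. Put $c=\mathbf E[f_\infty(\mathcal R)/\mathcal R]$, which depends on neither $D$ nor $a$. For a domain $U$ of generation $n$, define
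$$\xi_U=\int_U\frac{f(X_\ell)}{h(X_\ell+a)}\,Z_\ell^a(dz)\le C_aZ^a_\ell(U).$$
On $\Omega_a$ we have $Y_\ell(D)=\sum_U\xi_U$.

Given the first $n$ generations, the $\xi_U$ are independent. Along the subsequence, the conditional mean of their sum tends to $cZ^a_n(D)$ in $L^1$, by the convergence of the conditioned walk.

Split each $\xi_U$ according to whether it is at most $1$. Bound the first parts by their conditional variance, and the second parts by their mean. By (B.2), $\sum_U\xi_U$ differs from its conditional mean by at most $C_a(\sqrt{\delta_n}+\delta_n)$ in $L^1$. Letting $\ell$, $n$ and $a$ tend to infinity in this order gives $Y_\ell(D)\to cZ(D)$ in probability. $\square$

## References

[1] E. Aïdékon. Convergence in law of the minimum of a branching random walk. *Ann. Probab.* 41 (2013).

[2] E. Aïdékon. The extremal process in nested conformal loops. Unpublished manuscript (2015).

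[3] E. Aïdékon and Z. Shi. Weak convergence for the minimal position in a branching random walk: a simple proof. *Period. Math. Hungar.* 61 (2010).

[4] M. Aizenman. On the number of incipient spanning clusters. *Nuclear Phys. B* 485 (1997).

[5] J. Aru, E. Powell and A. Sepúlveda. Liouville measure as a multiplicative cascade via level sets of the Gaussian free field. arXiv:1701.05872.

[6] J. D. Biggins and A. E. Kyprianou. Measure change in multitype branching. *Adv. in Appl. Probab.* 36 (2004).

[7] M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. *Comm. Pure Appl. Math.* 69 (2016).

[8] M. Bramson and O. Zeitouni. Tightness for a family of recursion equations. *Ann. Probab.* 37 (2009).

[9] F. Camia and C. M. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268 (2006).

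[10] F. Caravenna and L. Chaumont. Invariance principles for random walks conditioned to stay positive. *Ann. Inst. Henri Poincaré Probab. Stat.* 44 (2008).

[11] H. Kesten and Y. Zhang. A central limit theorem for "critical" first-passage percolation in two dimensions. *Probab. Theory Related Fields* 107 (1997).

[12] R. Lyons. A simple path to Biggins' martingale convergence for branching random walk. In *Classical and Modern Branching Processes*, Springer (1997).

[13] T. Madaule. Convergence in law for the branching random walk seen from its tip. *J. Theoret. Probab.* 30 (2017).

[14] J. Miller, S. S. Watson and D. B. Wilson. Extreme nesting in the conformal loop ensemble. *Ann. Probab.* 44 (2016).

[15] O. Schramm, S. Sheffield and D. B. Wilson. Conformal radii for conformal loop ensembles. *Comm. Math. Phys.* 288 (2009).

[16] O. Schramm and S. Smirnov. On the scaling limits of planar percolation. *Ann. Probab.* 39 (2011).

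[17] C.-L. Yao. Limit theorems for critical first-passage percolation on the triangular lattice. *Stochastic Process. Appl.* 128 (2018).

[18] C.-L. Yao. Asymptotics for 2D critical and near-critical first-passage percolation. arXiv:1806.03737.
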